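\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\yy}{\mathbf y}
\newcommand{\zz}{\mathbf z}
\newcommand{\bth}{\boldsymbol\theta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\Area}{Area}

\title{\bf Existence of infinitely many $H$-bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
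We prove that a function $H$ on $\R^3$ which approaches a nonzero constant at infinity in a regular and monotone way is the mean curvature of infinitely many immersed spheres. Nothing is required of $H$ on compact sets, and there is no smallness, symmetry or energy condition. The result extends to curvatures that grow, or that decay like $|p|^{-m}$ with $m<1$; the exponent $1$ is sharp.
\end{abstract}

\section{Introduction}

Problem 59 in Yau's list \cite{Y} asks which functions on $\R^3$ are the mean curvature of a closed surface of given genus. In the parametric theory the basic case is that of the sphere. An \emph{$H$-bubble} is a nonconstant solution $\omega\colon\R^2\to\R^3$ of
\begin{equation}\label{problem}
\Delta\omega=2H(\omega)\,\omega_x\wedge\omega_y,\qquad \int_{\R^2}|\nabla\omega|^2<+\infty ,
\end{equation}
which extends smoothly to $\Sp^2$. By uniformization, every immersed sphere with mean curvature $H$ gives an $H$-bubble. If $H$ is a nonzero constant, all $H$-bubbles parametrize round spheres (Hopf \cite{Ho}, Brezis and Coron \cite{BC}).

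For variable $H$ the central case is
\begin{description}
\item[$\mathbf{(h_\infty)}$] $H(p)\to H_\infty\ne0$ as $|p|\to\infty$.
\end{description}
Caldiroli and Musina \cite{CM1} found an $H$-bubble of least energy under two further assumptions. One is the global bound $\sup_p|\nabla H(p)\cdot p|\,|p|<1$, for some choice of the origin. The other is that the mountain pass level lie strictly below the level $4\pi/(3H_\infty^2)$ of the spheres at infinity. A higher-dimensional minimax, again under global conditions, is carried out in \cite{CM3}. Other existence theorems for spheres are perturbative \cite{CM2,Fe}, concern large curvature near a critical point of $H$ \cite{Ca}, or use barriers and monotonicity in a shell \cite{TW}. Mazurowski \cite{Ma} removed the global bound by geometric measure theory, but he keeps the strict inequality and loses control of the topology. In closed manifolds, the general results of Cheng and Zhou \cite{CZ} and of Gao and Zhu \cite{GZ} give spheres for almost every multiple of the curvature. Tori with curvature $1+a|p|^{-m}$ at infinity are studied in \cite{CMu,CIM}.

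To our knowledge, the existence of even one $H$-bubble was open for $H$ equal to $1\pm|p|^{-m}$ outside a ball and arbitrary inside. We show that there are infinitely many. Besides $\mathbf{(h_\infty)}$, we only ask $H$ to be regular at infinity, in the following sense:
\begin{description}
\item[$\mathbf{(h_r)}$] for $|p|$ large, $H$ is smooth, $\nabla H(p)\cdot p\neq0$, and $|p|^k|\nabla^kH(p)|\le C_k|\nabla H(p)\cdot p|$ for every $k\ge1$.
\end{description}
In fact $\mathbf{(h_\infty)}$ can be replaced by a condition which, given $\mathbf{(h_r)}$, is weaker:
\begin{description}
\item[$\mathbf{(h_0)}$] for $|p|$ large, $|\nabla H(p)\cdot p|\le C|H(p)|$ and $|H(p)|\ge|p|^{\gamma-1}$, for some $\gamma>0$.
\end{description}

\begin{Theorem}\label{T:main}
Let $H$ satisfy $\mathbf{(h_r)}$ and either $\mathbf{(h_\infty)}$ or $\mathbf{(h_0)}$. Then there is a sequence of smooth immersions of $\Sp^2$ in $\R^3$ with mean curvature $H$, which leave every compact set and whose areas tend to infinity. In particular there are infinitely many geometrically distinct $H$-bubbles without branch points.
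\end{Theorem}

The theorem covers
$$
H(p)=H_\infty+a(p/|p|)\,|p|^{-m}+O(|p|^{-m'}),\qquad H_\infty\ne0,\quad m'>m>0,
$$
whenever the expansion can be differentiated and $a$ is a smooth function without zeros, of either sign and any size. It also covers logarithmic tails, the functions $a(p/|p|)|p|^{m}$ with $m>-1$, $m\ne0$, and every nonconstant polynomial whose leading part vanishes only at the origin. In each case $H$ may be changed at will on a compact set. The exponent $-1$ cannot be reached (Example \ref{Ex}).

The proof also shows that closed surfaces of large prescribed curvature can concentrate on a whole level surface of $H$, keeping its genus.

\begin{Theorem}\label{T:level}
Let $H$ be smooth near a closed connected embedded surface $S_0\subset\R^3$ on which $H=h_0\ne0$ and $\nabla H\ne0$. Assume that $h\mapsto h^4\int_{\{H=h\}}|\nabla H|^{-1}$, computed near $S_0$, has nonzero derivative at $h_0$. Then for every large $\lambda$ there is an immersion of $S_0$ with mean curvature $\lambda H$, whose image tends to $S_0$ in Hausdorff distance as $\lambda\to\infty$.
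\end{Theorem}

Our surfaces are not embedded. Also, we do not treat every $H$ satisfying $\mathbf{(h_\infty)}$: tails which oscillate, or for which $H-H_\infty$ changes sign, remain open.

The solutions are very far from the mountain pass level, and arise as follows. Let $H$ be close to $1$. A unit sphere is not in equilibrium, because it feels the force $\frac{8\pi}3\nabla H$. A large level surface $S$ of $H$ is not in equilibrium either, because it is almost flat and feels a pressure close to $2$. We attach to $S$ about $3/(4\pi|\nabla H|)$ unit spheres per unit area, each through one small catenoidal neck. The necks transmit the forces, which then balance the pressure. The spheres overlap, but each is attached only once, so the topology of $S$ does not change.

There are two main difficulties. First, the necks interact like a Coulomb gas with an unbounded number of particles, whose equilibria cannot be expected to be nondegenerate. We therefore minimize over the shape of the large sheet and maximize over the positions of the necks. Second, the energy of the sheet is in general not convex. We make it convex by coupling each normal displacement to a tangential one, which carries the necks along. This does not produce spurious solutions.

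Gluing spheres by catenoidal necks goes back to Kapouleas \cite{Ka}. Chains of spheres balanced by an external field appear in Butscher and Mazzeo \cite{BM} and in Butscher \cite{Bu}. Sheets with many logarithmic necks are the basis of the doubling constructions of Kapouleas and McGrath \cite{KM}, and Chu and Stern \cite{CS} place such necks at minimizers of a Coulomb energy, for generic metrics. Moving one particle to the best available point is a standard device for Coulomb systems; see \cite{RS}.

Finally, \eqref{problem} is compared in \cite{CM1} with the equation $-\Delta u+u=a(x)u^q$. In that comparison, Theorem \ref{T:main} corresponds to the multiplicity results of Wei and Yan \cite{WY} and of Cerami, Passaseo and Solimini \cite{CPS}, the latter also obtained by a max-min procedure. Here, however, neither symmetry nor smallness is needed, and $H$ may approach its limit from either side.

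\section{The variational approach}

Both theorems will follow by scaling from the next statement, whose proof occupies Sections 2, 3, 4.1 and the Appendix.

\begin{Theorem}\label{T:local}
Let $K_j\to K$ in $C^\infty(U)$, where $U$ is a neighborhood of a closed connected embedded surface $S_0=K^{-1}(0)$ and $\nabla K\neq0$. Let $\eps_j\to0^+$ and $\delta_j\to\delta_*\in[0,\infty)$, with $\delta_j\ge\eps_j^m$ for some $m$. Assume that $I'(0)\ne0$, where
$$I(k)=(1+\delta_*k)^4\int_{\{K=k\}}|\nabla K|^{-1}.$$
Then for large $j$ there is a smooth immersion $X_j$ of $S_0$ with mean curvature
$$H_j(p)=1+\delta_jK_j(\eps_jp).$$
Its area is comparable to $\delta_j^{-1}\eps_j^{-3}$, and $\eps_jX_j(S_0)\to S_0$ in Hausdorff distance.
\end{Theorem}

In this Section we introduce the large sheet and the spheres attached to it, and compute their energies.

\subsection{Notation and the potential of a sphere}

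We drop the index $j$, shrink $U$ so that $H\ge1/2$, and set
$$
R=\eps^{-1},\quad L=\log R,\quad \tau=\delta\eps,\quad \eta=\eps^{1/4},\quad \rho=\sqrt{\tau\eta},\quad A=\tau L^2,\quad \kappa=\eps L .
$$
Thus $|\nabla H|\asymp\tau\le C\eps$, $\log(1/\tau)\le CL$ and $\tau/\rho\le C\eps^{3/8}$. Constants $C$ and the symbol $o(1)$ are uniform in all the parameters below. We write $a\lesssim b$ for $|a|\le CL^Cb$. A function of $p$ is \emph{slow} if, as a function of $\eps p$, it is bounded in $C^\infty$. The symbol $\|\cdot\|_q$ denotes the $L^q$ norm, and $|\cdot|_k$ the $C^{k,1/2}$ norm computed with $\rho$ as the unit of length in the domain. We use standard elliptic estimates \cite{GT} without comment.

The mean curvature of a surface $X$ with unit normal $N$ is $H_X=\frac12\dv_XN$. Given a $2$-form $\Omega$ with $d\Omega=2H\,dp$, the energy is
$$\E(X)=\Area(X)-\int X^*\Omega .$$
Up to boundary terms, its first variation is $\int2(H_X-H)\dot X\cdot N$.

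Put $\ell(x)=(H(x)-|\nabla H(x)|)^{-1}$. For $e\in\Sp^2$ let $\Gamma(x,e)$ be the energy of the sphere with center $x+\ell(x)e$ and radius $\ell(x)$, oriented outward. Taylor's formula gives, in $C^\infty$ with respect to $(\eps x,e)$,
$$
\Gamma(x,e)=\frac{4\pi}{3H(x)^2}-\frac{8\pi}{3H(x)^4}\nabla H(x)\cdot e+O(\tau\eps).
$$
So $\Gamma(x,\cdot)$ has a unique maximum point $\nu(x)=-\nabla H/|\nabla H|+O(\eps)$, which is slow, and the Hessian there is negative and of size $\tau$. Set $W(x)=\Gamma(x,\nu(x))$. Then $(W-4\pi/3)/\delta$ is slow and
$$\nabla W=-\frac{8\pi}{3H^3}\nabla H+O(\tau\eps).$$
Let $S=\{W=4\pi/3\}$, oriented by $\nabla W$. Then $\eps S\to S_0$ smoothly, and $H=1+O(\tau)$ on $S$. Following the gradient lines of $W$ we get coordinates $\Psi(y,s)$, $y\in S$, with
$$
\Psi(y,0)=y,\qquad W(\Psi(y,s))=\tfrac{4\pi}3+\tau s,\qquad |\partial_s\Psi|=c:=\tau/|\nabla W|\asymp1 .
$$
The function $c$ is slow. We choose $\Omega$ so that $\Psi^*\Omega$ does not contain $ds$ and vanishes at $s=0$.

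Let $E(\sigma)$ be the energy of the level surface $\Psi(S,\sigma)$. Then $E'(\sigma)$ is the integral over this surface of $-2Hc+O(\eps)$. Hence $\eps^2E'$, as a function of $\eps\sigma$, converges smoothly to $-\frac3{4\pi}I(k)$, where the level $k=k(\eps\sigma)$ satisfies $k(0)=0$ and $k'(0)=-3/(8\pi)$. Therefore
\begin{equation}\label{E''}
E''(\sigma)=(E_*+o(1))R\quad\text{for }|\sigma|\le L^2,\qquad E_*=\tfrac{9}{32\pi^2}I'(0)\ne0 .
\end{equation}
The number of spheres will be
\begin{equation}\label{n}
n=\lfloor-E'(0)/\tau\rfloor\asymp R^2/\tau .
\end{equation}

\subsection{Graphs and tangential transport}

On $S$ let $\LL=c^{-1}\dv(c^2\nabla\,\cdot\,)$. This operator is self-adjoint for the weight $c$, and means will be taken with this weight. Let $P$ be the projection on the eigenfunctions of $-\LL$ with eigenvalue in $(0,\kappa]$. To a function $\varphi$ we associate the vector field
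\begin{equation}\label{xi}
\xi_\varphi=\kappa\,c\,\nabla(-\LL)^{-1}P\varphi,\qquad\text{so that}\qquad \dv(c\,\xi_\varphi)=-\kappa\,c\,P\varphi .
\end{equation}
Set $\|\xi\|_*=\eps\|\xi\|_\infty+\sum_{k=1}^6\|\nabla^k\xi\|_\infty$.

\begin{Lemma}\label{L:xi}
The field $\xi=\xi_\varphi$ satisfies
$$
\eps\|\xi\|_2+\|\nabla\xi\|_2\le C\kappa\|\varphi\|_2,\quad
\|\xi\|_\infty\le C\kappa L\|\varphi\|_2,\quad
\|\xi\|_*\le C\min\{\kappa^{3/2}\|\varphi\|_2,\ \kappa^2\|\varphi\|_1\}.
$$
\end{Lemma}

\begin{proof}
The first bound is the $H^2$ estimate on $\eps S$. The least positive eigenvalue is comparable to $\eps^2$. If the spectrum of $u$ lies in $(0,\mu]$, elliptic estimates on discs of radius comparable to $\mu^{-1/2}$ give $\|\nabla^ku\|_\infty\le C\mu^{(k+1)/2}\|u\|_2$. Split $P\varphi$ into $O(L)$ dyadic spectral blocks. The block at $\mu$ contributes at most $C\kappa\mu^{k/2}\|P\varphi\|_2$ to $\|\nabla^k\xi\|_\infty$. Now sum, and note that $\|P\varphi\|_2\le C\kappa^{1/2}\|\varphi\|_1$ by duality.
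\end{proof}

Write $y^\xi=\exp_y\xi(y)$. For a function $v$ on $S$ consider the transported graph
$$Y_{\xi,v}(y)=\Psi(y^\xi,v(y)).$$
Let $v=\sigma+u$ with $\sigma$ constant. The coordinates $\Psi$ are orthogonal, and $Y_{\xi,\sigma}$ is a reparametrization of $\Psi(S,\sigma)$. It follows that
\begin{equation}\label{graph}
\E(Y_{\xi,v})=E(\sigma)+\int_S\Big(a\,u+\tfrac12c^2|\nabla u|^2+b(\nabla u)\Big).
\end{equation}
Here $a$ and $b$ are slow in $y$ and depend smoothly, with uniform bounds, on $\zz=(\eps\xi,\nabla\xi,\eps\sigma,\eps u)$. The function $b$ is even in $\nabla u$, and $b=O(|\zz||\nabla u|^2+|\nabla u|^4)$. The function $a$ is the Jacobian of $y\mapsto y^\xi$ times the average, over $s$ between $\sigma$ and $v$, of the density of $E'(s)$ at $y^\xi$. Hence, at $\zz=0$,
\begin{equation}\label{a}
a=-2c+O(\eps),\qquad \partial_\xi a[\dot\xi]=-2\dv(c\,\dot\xi)+O(\eps)\big(\eps|\dot\xi|+|\nabla\dot\xi|\big).
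\end{equation}

\subsection{Attaching a sphere}

Fix $y\in S$ and set $t=\frac43|\nabla H(y)|$. We first define a model disc of revolution $M\subset\R^3$. Let $r$ be the distance from the $q_3$-axis and $z_0=t\arccosh(\rho/t)$. The part $M_1$ of $M$ is the catenoid
$$q_3=-z_0\pm t\arccosh(r/t),$$
with $r\le\rho$ on the upper sheet and $r\le t^{3/4}$ on the lower one. The part $M_2$ is the perturbed sphere
$$
q_0+(1+w(\omega))\omega,\quad\omega\in\Sp^2,\qquad w=\tfrac t2\big(1-\omega_3\log(1+\omega_3)\big),
$$
with the southern cap $r<t^{3/4}$ removed. Near the south pole $w=t\log r+O(t)$. We choose $q_0=(1+O(tL))e_3$ so that the constant terms match those of the lower sheet. The two graphs then differ by $O(t^{3/2})$ for $r\asymp t^{3/4}$, and we interpolate between them on $t^{3/4}\le r\le2t^{3/4}$. The normal $N$ points upward on the upper sheet and outward on $M_2$. A computation gives
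\begin{equation}\label{w}
(\Delta_{\Sp^2}+2)w=\tfrac32t\,\omega_3 ,
\end{equation}
so that $M_2$ has mean curvature $1-\frac34t\omega_3$ to first order.

On the upper half of $M_2$ we redefine $r$ to be comparable to $1$. On $M$, the norms $|\cdot|_k$ refer to the induced metric divided by $r^2$. We use cylindrical coordinates $(\zeta,\vartheta)$, where $r=t\cosh\zeta$ on $M_1$, $\omega_3=\tanh\zeta$ on $M_2$, and $\zeta$ increases upward on both. With a fixed bump function $\chi_0\ge0$ supported in $[-1,1]$, we define the $\R^2$-valued functionals
$$
Z_kf=\int_{M_k}f\,\chi_0(\zeta)(\cos\vartheta,\sin\vartheta)\,d\zeta\,d\vartheta,\qquad k=1,2 .
$$
They measure horizontal displacements of the neck and of the sphere. Let $\chi$ be a cut-off function on $M$, equal to $1$ on the upper sheet, and to $0$ on $M_2$ and on the lower sheet for $r\ge2t$. Let $V$ be a unit field equal to $N$, except on $\rho/2\le r\le\rho$ in the upper sheet, where it is interpolated so as to equal $e_3$ at $\partial M$. All these objects are rotationally invariant.

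Next we place $M$ on a graph. Using a positive frame at $y$ and $\exp_y$, identify the geodesic disc $D=D(y,\rho)$ with a Euclidean one. Given $v$ on $\partial D$, let $\tilde v$ be its $\LL$-harmonic extension, and put
$$s=\tilde v(y),\qquad g=c(y)(\tilde v-s).$$
Let $\xi$ be a field of the form \eqref{xi} and $\theta\in T_yS$. We assume
\begin{equation}\label{data}
|s|\le2L^2,\qquad|g|_2\lesssim\tau,\qquad\|\xi\|_*\lesssim\eps,\qquad|\theta|^2\le A .
\end{equation}
Define a chart and a similarity by
$$
\Phi_0(q)=\Psi\big((\exp_y(q_1,q_2))^\xi,\ s+q_3/c(y)\big),\qquad \Phi_1(q)=x+\ell(x)Oq,\qquad x=\Phi_0(0).
$$
Here $O$ is the rotation given by the frame, followed by the least rotation taking the normal of $S$ at $y$ to $e=(\nu(x)+\theta)/|\nu(x)+\theta|$. For $f$ vanishing on $\partial M$, the corresponding \emph{bud} is the immersed disc
$$
X(q)=\chi\,\Phi_0(q+FV)+(1-\chi)\,\Phi_1(q+FV),\qquad F=\chi g+f,\quad q\in M .
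$$
It has the same boundary as $Y_{\xi,\tilde v}|_D$.

\begin{Proposition}\label{P:bud}
Under \eqref{data} there is a unique $f$ with $f|_{\partial M}=0$, $Z_1f=Z_2f=0$ and $|f|_2\le\tau\eta^{1/2}$ such that
\begin{equation}\label{mult}
\partial_f\E(X)=\alpha\cdot Z_1+\beta\cdot Z_2\quad\text{for some }\alpha,\beta\in\R^2 .
\end{equation}
It depends smoothly on the data, and $|f|_2+|\alpha|+|\beta|\lesssim\tau\eta$. Define $\NN$ by
$$\E(X)-\E(Y_{\xi,\tilde v}|_D)=\tfrac{4\pi}3+\tau s+\NN .$$
Then:
\begin{description}
\item[$(i)$] $-C\tau|\theta|^2-C\tau^2L\le\NN\le-C^{-1}\tau|\theta|^2+C\tau^2L$.
\item[$(ii)$] For a variation $(\dot\xi,\dot s,\dot g)$, with $\mathsf d=\|\dot\xi\|_*+\eps|\dot s|$,
$$
\partial_{\xi,s}\NN\lesssim\tau\rho\,\mathsf d,\qquad
d^2\NN\lesssim\rho^2\mathsf d^2+\rho\,\mathsf d\,\|\nabla\dot g\|_2+\eta\|\nabla\dot g\|_2^2 .
$$
\item[$(iii)$] $\partial_g\NN[\dot g]=\int_{\partial D}k\,\dot g$ for a function $k$ with $|k|_1\lesssim\eta\tau/\rho$.
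\item[$(iv)$] Let $y$ move at unit speed, with the frame and $\theta$ parallel. If $\xi$ is fixed, and $v|_{\partial D}$ is fixed in the moving coordinates, the derivative of $\tau s+\NN$ is $\lesssim\eps\tau\rho$.
\end{description}
\end{Proposition}

The proof is in the Appendix. By uniqueness, the bud does not depend on the frame. Roughly speaking, a bud acts on the sheet as a point load $\tau$.

\section{Approximating problems}

Let $\mathcal Y$ be the set of pairs $(\yy,\bth)$, where $\yy=(y_1,\dots,y_n)\in S^n$ has mutual distances at least $4\rho$, and $\theta_i\in T_{y_i}S$ satisfies $|\theta_i|^2\le A$. This set is compact, and it is nonempty because $n\rho^2=o(R^2)$. Write $D_i=D(y_i,\rho)$ and $S'=S\setminus\bigcup\overline{D_i}$. Let $\CC_\yy$ be the convex set of Lipschitz functions $\varphi$ on $S$ with mean zero such that
$$
|\varphi|+\rho|\nabla\varphi|\le AL,\qquad \big|\varphi|_{\partial D_i}\big|_2\le AL\quad\text{for all }i.
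$$
A tilde denotes $\LL$-harmonic replacement in all the discs $D_i$.

For $|\sigma|\le L^2$ and $\varphi\in\CC_\yy$ put $v=\sigma+\varphi$ and $\xi=\xi_\varphi$. By Lemma \ref{L:xi}, \eqref{data} holds at every $y_i$. Let $\Sigma$ be the union of $Y_{\xi,v}|_{S'}$ and of the $n$ buds given by Proposition \ref{P:bud}. It is a Lipschitz immersed surface homeomorphic to $S_0$. We define
\begin{equation}\label{J}
J=\E(\Sigma)+\frac12\int_Sc^2|\nabla(\varphi-\tilde\varphi)|^2+\int_Sc\,\Pi(\varphi),\qquad \Pi(\varphi)=\frac{(|\varphi|-A)_+^2}{2\rho^2}.
\end{equation}
The second term only serves to determine $\varphi$ inside the discs. The third is a penalty, which will turn out to vanish. By \eqref{graph},
\begin{equation}\label{J2}
J=\frac{4\pi n}3+E(\sigma)+n\tau\sigma+\int_S\Big(\tfrac12c^2|\nabla\varphi|^2+c\,\Pi(\varphi)+a\tilde\varphi+b(\nabla\tilde\varphi)\Big)+\sum_i\big(\tau\tilde\varphi(y_i)+\NN_i\big).
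\end{equation}

\begin{Proposition}\label{P:min}
For $(\yy,\bth)\in\mathcal Y$ and $|\sigma|\le L^2$, the functional $J$ has a unique minimizer $\varphi\in\CC_\yy$. It satisfies $|\varphi|_2\le CA$ on $\overline{S'}$ and on each $\overline{D_i}$, and
\begin{equation}\label{convex}
J(\varphi')\ge J(\varphi)+C^{-1}\|\nabla(\varphi'-\varphi)\|_2^2\qquad\text{for }\varphi'\in\CC_\yy .
\end{equation}
Moreover
\begin{equation}\label{EL}
\LL\varphi=\Pi'(\varphi)-\Lambda+G+\sum_i\mu_i ,
\end{equation}
where $\Lambda$ is a constant, $|\Lambda|+|\Pi'(\varphi)|\le C\tau/\rho^2$, $G=-2\cdot\mathbf 1_{S'}+o(1)$ piecewise in $|\cdot|_0$, and $\mu_i$ is a measure on $\partial D_i$ with density $\tau(1+o(1))/(2\pi\rho\,c(y_i))$ in $|\cdot|_1$. If $E_*>0$, there is also a unique joint minimizer in $(\sigma,\varphi)$, and \eqref{convex} holds for it, with any $\sigma'\in[-L^2,L^2]$ on the left.
\end{Proposition}

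By uniqueness and compactness, minimizers and minima depend continuously on the parameters. So we can choose $(\yy,\bth,\sigma,\varphi)$ achieving
\begin{equation}\label{maxmin}
\max_{\yy,\bth}\ \min_{\sigma,\varphi}J\quad\text{if }E_*>0,\qquad\qquad \max_{\yy,\bth,\sigma}\ \min_{\varphi}J\quad\text{if }E_*<0 .
\end{equation}

\begin{Proposition}\label{P:max}
A solution of \eqref{maxmin} satisfies:
\begin{description}
\item[$(i)$] $|\sigma|<L^2$ and $|\theta_i|^2<A$ for all $i$;
\item[$(ii)$] $\|\varphi\|_\infty\le C\tau L<A$;
\item[$(iii)$] $\operatorname{dist}(y_i,y_k)>4\rho$ for $i\ne k$.
\end{description}
\end{Proposition}

\subsection{Proof of Proposition \ref{P:min}}

Let $\langle\psi\rangle_y$ be the value at $y$ of the $\LL$-harmonic extension of $\psi|_{\partial D(y,\rho)}$. Comparing averages on $O(L)$ dyadic circles around $y$, one gets
\begin{equation}\label{trace}
|\langle\psi\rangle_y|\le C\sqrt L\,\|\nabla\psi\|_2\qquad\text{if $\psi$ has mean zero.}
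\end{equation}

\emph{Step 1: convexity.} Differentiate \eqref{J2} twice in a direction $(\dot\sigma,\dot\varphi)$, leaving out the convex term $\Pi$. Call a term negligible if it is
$$o\big(R\dot\sigma^2+\|\nabla\dot\varphi\|_2^2+\kappa\|\dot\varphi\|_2^2\big).$$
We have $\|\dot{\tilde\varphi}-\dot\varphi\|_2\le C\rho\|\nabla\dot\varphi\|_2$. By Lemma \ref{L:xi}, $\|\dot\zz\|_2\le C(|\dot\sigma|+\kappa\|\dot\varphi\|_2+\eps\rho\|\nabla\dot\varphi\|_2)$. Since $\eps=o(\kappa)$, the quantities $\|\dot\zz\|_2^2$, $\eps\|\dot\varphi\|_2^2$ and $|\dot\sigma|\|\dot\varphi\|_2$ are negligible. As $\zz$, $\tilde\varphi$ and $\nabla\tilde\varphi$ tend to zero uniformly, the contribution of $b$ is negligible. By \eqref{a} and \eqref{xi}, that of $a\tilde\varphi$ is, up to negligible terms,
$$-4\int_S\dot\varphi\,\dv(c\,\xi_{\dot\varphi})=4\kappa\int_Sc\,(P\dot\varphi)^2 .$$
For the buds, \eqref{trace}, Lemma \ref{L:xi} and $n\rho^2\asymp R^2\eta$ give
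$$
\sum_i\rho^2\mathsf d_i^2\lesssim\eta\big(\dot\sigma^2+\|\nabla\dot\varphi\|_2^2+\kappa\|\dot\varphi\|_2^2\big),\qquad
\sum_i\|\nabla\dot g_i\|_2^2\le C\|\nabla\dot\varphi\|_2^2 .
$$
So $\sum d^2\NN_i$ is negligible by Proposition \ref{P:bud}$(ii)$. What remains is
$$
E''(\sigma)\dot\sigma^2+\int_Sc^2|\nabla\dot\varphi|^2+4\kappa\int_Sc\,(P\dot\varphi)^2 .
$$
By the definition of $P$, the last two terms control $\|\nabla\dot\varphi\|_2^2+\kappa\|\dot\varphi\|_2^2$. Hence $J$ is uniformly convex in $\varphi$, and by \eqref{E''} it is so in $(\sigma,\varphi)$ if $E_*>0$. It now suffices to find, for each $\sigma$, a critical point with the stated bounds.

\emph{Step 2: the equation.} Let $\mathcal K\subset\CC_\yy$ consist of the functions with $|\varphi|_2\le AL$ on $\overline{S'}$ and on each $\overline{D_i}$. We compute the first variation at $\varphi\in\mathcal K$ in a direction $\psi$. The part due to the variation of $\xi$ can be written as
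\begin{equation}\label{Xi}
\partial_\xi J[\xi_\psi]=\int_Sc\,\Xi\,\psi,\qquad \Xi=P\Xi .
\end{equation}
By \eqref{J2} and Proposition \ref{P:bud}$(ii)$, it is $\lesssim R^2(\tau^2/\rho^2+\rho)\|\xi_\psi\|_*\lesssim\eta\|\psi\|_1$. Thus $\Xi\lesssim\eta$, and also $\nabla\Xi\lesssim\eta$ because $\Xi=P\Xi$.

Now fix $\xi$. After an integration by parts, the terms $a\tilde\varphi+b(\nabla\tilde\varphi)$ give three densities. The first is $-2c+o(1)$, on $S'$. The second is $\lesssim\eta\tau/\rho$, on the circles $\partial D_i$. The third is a bounded density on $D_i$ tested against $\tilde\psi$, which amounts to a density $O(\rho)=O(\eta\tau/\rho)$ on $\partial D_i$. By Proposition \ref{P:bud}$(ii)$ and $(iii)$, the last sum in \eqref{J2} gives the density $\tau(1+o(1))/(2\pi\rho)$ on $\partial D_i$. So the Euler equation is \eqref{EL}, where $\Lambda$ is the multiplier for the mean, and $G=G[\varphi]$, $\mu_i=\mu_i[\varphi]$ have the stated form for every $\varphi\in\mathcal K$.

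\emph{Step 3: a fixed point.} Freeze $G$ and $\mu_i$. Then \eqref{EL} has a unique solution $(\varphi,\Lambda)$ with $\varphi$ of mean zero, by convex minimization. Take a continuous function $\psi_0$, supported in the annuli $D(y_i,2\rho)\setminus D_i$, with $|\psi_0|_2\le C\tau$ there, whose normal derivative has the same jumps as that of $\varphi$. Then
\begin{equation}\label{psi0}
|\LL(\varphi-\psi_0)-\Pi'(\varphi)+\Lambda|\le C\tau/\rho^2 .
\end{equation}
Apply the maximum principle at the extrema of $\varphi-\psi_0$. As $\Pi'$ is nondecreasing and $\rho^{-2}$-Lipschitz, we find $|\Pi'(\varphi)-\Lambda|\le C\tau/\rho^2$ everywhere. Since $\varphi$ vanishes somewhere, $|\Lambda|+|\Pi'(\varphi)|\le C\tau/\rho^2$, and so $|\varphi|\le A+C\tau$. Schauder estimates for the transmission problem give $|\varphi|_2\le CA$ piecewise.

We have thus defined a map of $\mathcal K$ into itself. The set $\mathcal K$ is convex and compact in $C^0$, and the map is continuous by compactness and uniqueness. Schauder's theorem provides the required critical point. \qed

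\subsection{Proof of Proposition \ref{P:max}}

\emph{Proof of $(i)$.} Use \eqref{J2} for a lower bound on $J$, and $\varphi=0$ for an upper bound on its minimum. By \eqref{E''}, \eqref{n} and $R^2AL\le CRL^3$, we get for all parameters
$$
\min_\varphi J=\frac{4\pi n}3+E(0)+\frac12(E_*+o(1))R\sigma^2+O(RL^3).
$$
Hence $\sigma^2\le CL^3$ in both cases of \eqref{maxmin}. By Proposition \ref{P:bud}$(i)$, replacing $\theta_i$ by $0$ raises $J$ by at least $C^{-1}\tau|\theta_i|^2-C\tau^2L$, whatever $\sigma$ and $\varphi$ are. Hence $|\theta_i|^2\le C\tau L<A$.

\medskip
\emph{Proof of $(ii)$.} We will move a bud from the lowest point of the sheet to the highest one. By \eqref{psi0} and Harnack's inequality, $\varphi$ differs from its minimum by at most $C\tau$ within distance $20\rho$ of a minimum point. The same is true for the maximum.

Suppose that the minimum is attained in $S'$. There $\LL\varphi\ge0$, so $\Pi'(\min\varphi)-\Lambda-2\ge-o(1)$. As $\Pi'$ is nondecreasing, $\LL\varphi\ge\sum\mu_i-o(1)$ on all of $S$. Integrating, we get $n\tau=o(R^2)$, against \eqref{n}. So the minimum is attained in some $\overline{D_i}$, and
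\begin{equation}\label{low}
\langle\varphi\rangle_{y_i}\le\min\varphi+C\tau .
\end{equation}

Next multiply \eqref{EL} by $c(A-\varphi)$ and integrate. The left side is nonnegative, and $(A-\varphi)\Pi'(\varphi)\le0$. Therefore $\Lambda A\int_Sc\le CAR^2$, that is, $\Lambda\le C$. Let $y^*$ be a maximum point. On $D(y^*,10\rho)$ we have $\varphi\ge-C\tau$, hence $\Pi'(\varphi)\ge0$ and $\LL\varphi\ge\sum\mu_k-C$. If some $y_k$ were within $4\rho$ of $y^*$, Green's formula on this disc would give
$$\varphi(y^*)\le\max\varphi-C^{-1}\tau+C\rho^2<\max\varphi .$$
So replacing $(y_i,\theta_i)$ by $(y^*,0)$ gives a new element of $\mathcal Y$.

Let $J'$ be the new functional and $(\sigma',\varphi')$ its minimizer, with $\sigma'=\sigma$ if $E_*<0$. The circle $\partial D_i$ lies in the region where $\varphi'$ is regular, so $\varphi'\in\CC_\yy$. Compare $J'$ and $J$ at $(\sigma',\varphi')$ by means of \eqref{J2}. The field $\xi$ is the same for both. The integrals differ only on two discs, and by $o(\tau^2)$. Put $T(\psi)=\langle\psi\rangle_{y^*}-\langle\psi\rangle_{y_i}$. By maximality, Proposition \ref{P:bud}$(i)$, \eqref{convex} and \eqref{trace},
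\begin{align*}
J(\sigma,\varphi)\ge J'(\sigma',\varphi')&\ge J(\sigma',\varphi')+\tau T(\varphi')-C\tau^2L\\
&\ge J(\sigma,\varphi)+\tau T(\varphi)+C^{-1}\|\nabla(\varphi'-\varphi)\|_2^2-C\tau\sqrt L\,\|\nabla(\varphi'-\varphi)\|_2-C\tau^2L .
\end{align*}
Thus $T(\varphi)\le C\tau L$. By \eqref{low} and the bound near $y^*$, the oscillation of $\varphi$ is at most $C\tau L$. This proves $(ii)$. In particular the penalty vanishes, and integration of \eqref{EL} gives $|\Lambda|\le C$.

\medskip
Before proving $(iii)$ we record the first order conditions. Regard $J$ as a function of $v=\sigma+\varphi$. When the points move with velocities $\dot y_i$, we transport the frames and the $\theta_i$ in parallel and replace $v$ by $v\circ T_h^{-1}$. Here $T_h$ is a smooth family of diffeomorphisms, supported in $\bigcup D(y_i,2\rho)$, which on $D(y_i,3\rho/2)$ takes the old normal coordinates to the new ones. Its generator $\dot T$ satisfies $|\dot T|+\rho|\nabla\dot T|\le C|\dot y_i|$ on $D(y_i,2\rho)$. We call this a \emph{motion}.

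\begin{Lemma}\label{L:first}
At a solution of \eqref{maxmin}, $J$ is stationary with respect to $v$ and $\bth$. Its derivative is nonpositive along each motion which, for small $h\ge0$, keeps the mutual distances at least $4\rho$.
\end{Lemma}

\begin{proof}
Stationarity in the minimized variables follows from Proposition \ref{P:min} and $(i)$. Consider a one-sided admissible curve of maximized variables. Identify the spaces of functions $\varphi$ by composing with $T_h$ and subtracting the mean. Let $J_h$ be the resulting functionals and $u_h$ their minimizers. Then
$$J_h(u_h)\le J_0(u_0)\le J_0(u_h).$$
By compactness and uniqueness, $u_h\to u_0$ piecewise in $C^2$, and $\partial_hJ_h$ is continuous under this convergence. Hence $\partial_hJ_h(u_0)\le0$ at $h=0$. By $(i)$, this gives stationarity in $\bth$ and $\sigma$. Once $\partial_\sigma J=0$ is known, the subtraction of the mean does not affect the derivative along a motion.
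\end{proof}

\emph{Proof of $(iii)$.} Suppose that $\operatorname{dist}(y_1,y_2)=4\rho$ along a subsequence. Put $r_1=\sqrt\tau\,\eta^{1/4}$, so that $\rho\ll r_1\ll\sqrt\tau$. In Green's formula on $D(y_1,\sqrt\tau)$, each $y_k\in D(y_1,2r_1)$ lowers the value at the center by at least $C^{-1}\tau L$. By $(ii)$, the number of such points is bounded.

Subtract the Green potentials of their measures $\mu_k$ from $\varphi$. On $D(y_1,r_1)$ the remainder is $O(\tau L)$, and $\LL$ applied to it is bounded. So its gradient on $D(y_1,r_1/2)$ is $O(\tau L/r_1+r_1)=o(\tau/\rho)$.

Pass to a further subsequence and rescale by $\rho$ around $y_1$. The points which stay at bounded distance converge to distinct points $z_1,\dots,z_p\in\R^2$, with $p\ge2$. The others go to infinity. Locally uniformly outside the closed unit discs centered at the $z_k$,
$$
\frac\rho\tau\nabla\varphi\ \longrightarrow\ \frac1{2\pi c_0^2}\sum_{k=1}^p\nabla\log|z-z_k|,\qquad c_0=\lim c(y_1).
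$$

Consider the motion with $\dot y_k=z_k$ for $k\le p$, the other points being fixed. It is admissible, since it dilates the cluster. We differentiate \eqref{J2}, with $\sigma$ fixed and $\varphi$ replaced by $\varphi\circ T_h^{-1}$. Since $\|\dot\varphi\|_1\lesssim\tau\rho$, the term $a\tilde\varphi$ and the variation of $\xi$ contribute $\lesssim\tau\rho$. The term $b$ contributes $\lesssim\eta\tau^2/\rho$. The buds contribute $\lesssim\eps\tau\rho$, by Proposition \ref{P:bud}$(iv)$. All these are $o(\tau^2/\rho)$. The Dirichlet integral contributes
$$
\int_Sc^2\Big(\tfrac12|\nabla\varphi|^2\dv\dot T-\nabla\varphi\cdot\nabla\dot T\,\nabla\varphi\Big)+o(\tau^2/\rho).
$$
In the limit the stress tensor $\nabla\varphi\otimes\nabla\varphi-\frac12|\nabla\varphi|^2\,\mathrm{Id}$ is divergence free outside the discs. So the integral reduces to residues at the $z_k$, and the derivative of $J$ equals
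$$
\frac{\tau^2}{\rho}\bigg(\frac1{2\pi c_0^2}\sum_{k\ne l}\frac{(z_k-z_l)\cdot z_k}{|z_k-z_l|^2}+o(1)\bigg)=\frac{\tau^2}\rho\bigg(\frac{p(p-1)}{4\pi c_0^2}+o(1)\bigg)>0 .
$$
This contradicts Lemma \ref{L:first}. \qed

\section{Proof of the main theorem}

\subsection{Case of a slowly varying curvature}

We prove Theorem \ref{T:local}. Take a solution of \eqref{maxmin}. By Proposition \ref{P:max} and Lemma \ref{L:first}, the penalty vanishes and $J$ is stationary with respect to $v$, $\bth$ and all motions. We have to show that $\Sigma$ is stationary for $\E$. With $\Xi$ as in \eqref{Xi}, for each of these variations we have
\begin{equation}\label{frozen}
\text{derivative of $J$ with $\xi$ frozen}\ =-\int_Sc\,\Xi\,\dot v .
\end{equation}
Set $m_i=\int_{D(y_i,2\rho)}|\Xi|$. These discs are disjoint, so $\sum m_i\le\|\Xi\|_1$.

The first variation of $\E$ at $\Sigma$ is an $\R^3$-valued measure $\mathbf R_0+\sum_i(\mathbf k_i+\mathbf r_i)$. Here $\mathbf R_0$ is a normal density on the graph over $S'$, and $\mathbf k_i$ is the sum of the two outer conormals along the $i$-th circle. The part $\mathbf r_i$ is a normal density on the $i$-th bud. It is determined by the multipliers $\alpha_i,\beta_i$ in \eqref{mult}, and its mass is at most $C(|\alpha_i|+|\beta_i|)$. By \eqref{mult}, derivatives of $\E(\Sigma)$ can be computed with the functions $f_i$ held fixed. When $t$ varies, we identify the model discs by maps which fix the boundary and preserve $(\zeta,\vartheta)$ on the supports of $Z_1,Z_2$.

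Call a vector \emph{horizontal} if it is tangent to a level surface of $W$. The graph has slope $\lesssim\tau/\rho$, and so has each bud along its boundary. The density of $\mathbf k_i$ is the difference of two close unit vectors orthogonal to the circle, so it is orthogonal to the circle and to their sum. Hence the horizontal parts of $\mathbf R_0$ and $\mathbf k_i$ are $\lesssim(\tau/\rho)|\mathbf R_0|$ and $\lesssim(\tau/\rho)|\mathbf k_i|$. We now apply \eqref{frozen} to four kinds of variations.

\emph{(a)} Variations of $v$ supported in $S'$ give $|\mathbf R_0|\le C|\Xi|$. Those supported in $D_i$ give $\LL(v-\tilde v)=\Xi$ in $D_i$.

\emph{(b)} Take $\dot v$ supported in $D(y_i,2\rho)$ and $\LL$-harmonic in $D_i$, with $|\dot v|\le1$ and any smooth trace on $\partial D_i$. The second term of \eqref{J} does not change. The velocity of the bud is bounded, and on its boundary it is $\dot v\,\partial_s\Psi$. Therefore the mass of $\mathbf k_i$ satisfies
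$$\|\mathbf k_i\|\le C(m_i+|\alpha_i|+|\beta_i|).$$

\emph{(c)} A variation of $\theta_i$ rotates the sphere about the point $x$. For $|\dot\theta_i|=1$, the normal velocity is $\dot\theta_i\cdot\omega+o(1)$ on the support of $Z_2$, and is $\lesssim\tau$ on that of $Z_1$. The circle and the graph do not move. Hence $|\beta_i|=o(|\alpha_i|)$.

\emph{(d)} Consider a motion of $y_i$ alone, with $|\dot y_i|=1$. Parametrizing through $T_h$, the velocity of the graph and of the circle is bounded and horizontal. On the supports of $Z_1$ and $Z_2$ the velocity of the bud is $\dot y_i+o(1)$. So $\mathbf r_i$ contributes
$$-C_0\,\alpha_i\cdot\dot y_i+o(|\alpha_i|)+O(|\beta_i|),$$
with a fixed $C_0>0$. The right side of \eqref{frozen} is $\lesssim(\tau/\rho)m_i$, because $\dot v=-\dot T\cdot\nabla v$. In the moving coordinates $v$ is fixed and the coefficients of $\LL$ vary at rate $O(\eps)$, so $\tilde v$ varies at a rate $\lesssim\eps\tau$. By (a) and $v-\tilde v\lesssim\tau$, the derivative of the second term of \eqref{J} is then $\lesssim\eps\tau m_i$. Using (c), we obtain $|\alpha_i|\lesssim(\tau/\rho)(m_i+\|\mathbf k_i\|)$.

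Together, (b), (c) and (d) yield
\begin{equation}\label{small}
\|\mathbf k_i\|\le Cm_i,\qquad|\alpha_i|+|\beta_i|\lesssim(\tau/\rho)\,m_i .
\end{equation}
Finally we vary $\xi$ alone, which in \eqref{J} affects only $\E(\Sigma)$. The velocity is bounded by $C\|\dot\xi\|_\infty$ on $\Sigma$, and is horizontal on the graph and on the circles. By (a) and \eqref{small},
$$\partial_\xi J[\dot\xi]\lesssim(\tau/\rho)\,\|\Xi\|_1\|\dot\xi\|_\infty .$$
Take $\dot\xi=\xi_\Xi$. By \eqref{Xi}, Lemma \ref{L:xi} and $\|\Xi\|_1\le CR\|\Xi\|_2$,
$$
\|\Xi\|_2^2\lesssim\frac\tau\rho\,R\,\kappa\,\|\Xi\|_2^2\lesssim\eps^{3/8}\|\Xi\|_2^2 .
$$
Thus $\Xi=0$, and by (a) and \eqref{small} the whole first variation vanishes. So the pieces of $\Sigma$ meet in a $C^1$ way and have mean curvature $H$. By elliptic regularity, $\Sigma$ is a smooth immersed surface. Its area is comparable to $n$, and it lies within Hausdorff distance $CL^2$ of $S$. \qed

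\medskip
\noindent{\bf Proof of Theorem \ref{T:level}.} Reversing the orientation, we may assume $h_0>0$. Apply Theorem \ref{T:local} with $K=H/h_0-1$, $\delta=1$ and $\eps=(\lambda h_0)^{-1}$, along any sequence $\lambda\to\infty$. Then dilate the surface by $\eps$. \qed

\subsection{General case}

\noindent{\bf Proof of Theorem \ref{T:main}.} Let $H_r(p)=\nabla H(p)\cdot p$. By $\mathbf{(h_r)}$, $|\nabla H_r|\le C|H_r|/|p|$ for large $|p|$. So $|H_r|$ is comparable to a constant on each dyadic shell, and $|H_r|\ge|p|^{-C}$. Under $\mathbf{(h_\infty)}$ we get $|H_r(p)|\le C|H(2p)-H(p)|\to0$, and therefore $\mathbf{(h_0)}$ holds in every case. Reversing the orientation, we may assume $H>0$ near infinity.

For $\varrho$ large set $h=H(\varrho e_1)$, $u=|H_r(\varrho e_1)|$, and
$$
K_\varrho(p)=\frac{H(\varrho p)-h}{u},\qquad\delta=\frac uh,\qquad\eps=\frac1{\varrho h}.
$$
Then $h^{-1}H(p/h)=1+\delta K_\varrho(\eps p)$. By $\mathbf{(h_0)}$ we have $\eps\le\varrho^{-\gamma}$, $\delta\le C$ and $h\le\varrho^C$. Hence $\delta\ge\eps^m$ for a fixed $m$.

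By $\mathbf{(h_r)}$ the functions $K_\varrho$ are bounded in $C^\infty_{loc}(\R^3\setminus\{0\})$, and $|\nabla K_\varrho\cdot p|$ is locally bounded from below. Moreover $H$ is strictly monotone along rays, and $|p||\nabla H|\le C|H_r|$. So $\{K_\varrho=0\}$ is a radial graph over $\Sp^2$, contained in a fixed compact shell.

It remains to choose $\varrho$. Consider
$$
\mathcal I(\varrho)=\int_{\{H=h\}}\frac{H^4}{|\nabla H|}\asymp\frac{h^4\varrho^3}{u}\ge C^{-1}(h\varrho)^3\ge C^{-1}\varrho^{3\gamma},
$$
the integral being taken on the radial graph through $\varrho e_1$. By this growth, there is a sequence $\varrho_j\to\infty$ along which $\varrho\,\mathcal I'(\varrho)/\mathcal I(\varrho)\ge\gamma$. By scaling, this ratio equals
$$
\pm\frac d{dk}\Big|_{k=0}\log\bigg((1+\delta k)^4\int_{\{K_\varrho=k\}}|\nabla K_\varrho|^{-1}\bigg).
$$
Along a subsequence, $K_{\varrho_j}\to K$ and $\delta_j\to\delta_*$. Then $S_0=\{K=0\}$ is a radial graph over $\Sp^2$, and $I'(0)\ne0$. Let $X_j$ be given by Theorem \ref{T:local}. The immersed spheres $X_j/h_j$ have mean curvature $H$. Their distance from the origin is comparable to $\varrho_j$, and their area is at least $C^{-1}h_j\varrho_j^3\to\infty$. \qed

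\begin{Example}\label{Ex}
For every $a\ne0$, however small, $H(p)=1+a(1+|p|^2)^{-1}$ satisfies $\mathbf{(h_r)}$ and $\mathbf{(h_\infty)}$. So it admits immersed $H$-spheres of arbitrarily large area, in contrast with Hopf's theorem for $a=0$.

Now let $H(p)=\frac12(1+|p|^2)^{-m/2}$ with $m>0$. If $m<1$, there are infinitely many $H$-bubbles by Theorem \ref{T:main}. If $m\ge1$ there is none, although $\mathbf{(h_r)}$ and the first inequality in $\mathbf{(h_0)}$ still hold. Indeed $|H(p)||p|\le\frac12$, so \eqref{problem} gives $\Delta|\omega|^2\ge|\nabla\omega|^2$, and $\omega$ is constant.
\end{Example}

\appendix
\section{Appendix}

Here we prove Proposition \ref{P:bud}. In the metric divided by $r^2$, the surface $M$ is a capped cylinder of length $O(L)$. Therefore
\begin{equation}\label{hardy}
\int_Mr^{-2}\lesssim1,\qquad\int_Mr^{-2}f^2\lesssim\int_M|\nabla f|^2\quad\text{for }f\in H^1_0(M).
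\end{equation}

\subsection{Linear estimates}

Let $Q(f)=\int_M|\nabla f|^2-|I\!I|^2f^2$, where $I\!I$ is the second fundamental form. Let $\mathcal H=\{f\in H_0^1(M):Z_1f=Z_2f=0\}$, with the Dirichlet norm.

\begin{Lemma}\label{L:linear}
The form $Q$ defines an isomorphism $\mathcal H\to\mathcal H^*$ whose inverse has norm $\lesssim1$. If $f\in\mathcal H$ solves $-r^2(\Delta+|I\!I|^2)f=\psi$ modulo the densities of $Z_1,Z_2$, then $|f|_2$ and the multipliers are $\lesssim|\psi|_0$.
\end{Lemma}

\begin{proof}
On $M_1$ the form is exactly
$$\int\big(f_\zeta^2+f_\vartheta^2-2\sech^2\zeta\,f^2\big)\,d\zeta\,d\vartheta .$$
On $M_2$ it has the same expression, up to an error $\lesssim t^{1/2}\int(|\nabla f|^2+r^{-2}f^2)$. By \eqref{hardy} this error can be disregarded. The variable $\zeta$ ranges in $[-\zeta_1,\zeta_2]$ on $M_1$ and in $[-\zeta_3,\infty)$ on $M_2$, with $\zeta_k\le CL$ and $e^{-\zeta_k}\le C\eta$. The two left endpoints are glued. We separate the Fourier modes in $\vartheta$.

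Modes of order at least $2$ are uniformly coercive. For order $1$, the form $\int_\R f'^2+f^2-2\sech^2\zeta\,f^2$ is nonnegative, with kernel spanned by $\sech\zeta$. This function is excluded by the constraint. So the constrained form is uniformly coercive on long intervals, even with free endpoints: otherwise a sequence normalized in $H^1$ would have a nonzero weak limit in the kernel.

For order $0$, the homogeneous equation has the solutions $\tanh\zeta$ and $\zeta\tanh\zeta-1$. The solution bounded at the pole of $M_2$ is $\tanh\zeta$. Its Cauchy data at the junction are $(-1,0)+O(\eta^2)$. Hence it continues to $M_1$ as $\tanh\zeta+o(1)$, and equals $1+o(1)$ on $\partial M$. Variation of constants then bounds the inverse by a power of $L$.

For the second statement, \eqref{hardy} shows that the right side has norm $\lesssim|\psi|_0$ in $\mathcal H^*$. This bounds $\|\nabla f\|_2$ and $\|f/r\|_2$. Testing with fixed functions bounds the multipliers, and local Schauder estimates give the rest.
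\end{proof}

\subsection{Existence of the bud}

Pull everything back by the similarity $\Phi_1$. The energy is divided by $\ell^2$, and the curvature becomes $\hat H=\ell\,H\circ\Phi_1$. The bud becomes $\bar q+\chi B(\bar q)$, where $\bar q=q+FV$ and $B=\Phi_1^{-1}\circ\Phi_0-\mathrm{id}$. By \eqref{data} and the choice of $\ell$ and $t$,
\begin{equation}\label{B}
B(0)=0,\qquad\|B\|_{C^4(|q|\le1)}\lesssim\eta,\qquad\big\|\hat H-1+\tfrac34t(q_3-1)\big\|_{C^3(|q|\le3)}\lesssim\tau\eta .
\end{equation}
The derivatives of order $k=1,2$ of $B$, $(\hat H-1)/\tau$ and $\ell$ with respect to $(\xi,s)$ are $\lesssim\mathsf d^k$. Indeed these are smooth functions of $\eps s$, $\eps\xi$ and the derivatives of $\xi$.

Let $\mathcal T(f)$ be the density of $\partial_f\E$ with respect to $r^{-2}$ times the area of $M$. It equals $2r^2(H_X-\hat H)$ up to a factor close to $1$. We claim that $|\mathcal T(0)|_0\lesssim\tau\eta$. There are three sources of error.
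\begin{itemize}
\item \emph{The model.} On $M_1$ the mean curvature vanishes and $r^2\le\rho^2+t^{3/2}$. In the interpolation region the error is $\lesssim t^{3/2}$. On the rest of $M_2$, by \eqref{w} and \eqref{B}, it is $\lesssim\tau\eta+t^2+t^3/r^2$.
\item \emph{The function $\chi g$.} As $g(0)=0$, we have $|g|/r+|\nabla g|+r|\nabla^2g|\lesssim\tau/\rho$. The flat Laplacian of $g$ is $\lesssim\eps\tau/\rho$. On the upper sheet, for $r\ge2t$, the metric is flat up to $O(t^2/r^2)$, and $r^2|I\!I|^2=2t^2/r^2$. Also $V-N=O(t/\rho)$. So the linear and the nonlinear terms in $\chi g$ are all $\lesssim\tau^2/\rho$.
\item \emph{The distortion $B$.} It contributes $\lesssim r^2(\eta|I\!I|+\eta)\lesssim\tau\eta$ on the support of $\chi$.
\end{itemize}
This proves the claim.

The operator $\mathcal T$ is $r$ times a smooth function, with uniform bounds, of $F/r$, $\nabla F$ and $r\nabla^2F$. Since $r\ge t$, it follows that $d\mathcal T(f)$ differs from $-r^2(\Delta+|I\!I|^2)$ by an operator of norm $\lesssim\eta+|f|_2/\tau$. By Lemma \ref{L:linear}, the contraction principle applies in the ball $|f|_2\le\tau\eta^{1/2}$. It gives existence, uniqueness and the bounds on $f,\alpha,\beta$. Smooth dependence follows from the implicit function theorem.

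\subsection{Energy estimates}

Write $\NN=\mathcal G+\Gamma(x,e)-W(x)$, where $\mathcal G$ is the energy of the bud minus those of the disc $Y_{\xi,\tilde v}|_D$ and of the sphere defining $\Gamma(x,e)$. We have $W(x)-\Gamma(x,e)\asymp\tau|\theta|^2$. The derivatives of this difference with respect to $\eps x$ are $O(\tau|\theta|^2)\lesssim\tau^2$. So it suffices to estimate $\mathcal G$.

\emph{Proof of $(i)$.} We show that $|\mathcal G|\le C\tau^2L$. In the chart $\Phi_0$, the upper sheet over $3t\le r\le\rho$ is the graph of $g+z+f'$. Here $z=t\arccosh(r/t)-z_0$ and $|f'|+r|\nabla f'|\lesssim\tau\eta$. By the expansion \eqref{graph}, its energy exceeds that of the corresponding part of the disc by
$$\int\Big(\tfrac12|\nabla z|^2+\nabla z\cdot\nabla g\Big)+o(\tau^2).$$
The first term is $O(\tau^2L)$. The second is $o(\tau^2)$, because $z$ is radial and the flux of $\nabla g$ through circles is $\lesssim\eps\tau$.

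In the coordinates $\Phi_1$, the lower part of the bud, for $r\ge3t$, is a radial graph over the unit sphere centered at $q_0$. Its height has squared $H^1$ norm $O(\tau^2L)$. Since $\hat H=1+O(\tau)$, the energies of the graph and of the sphere differ there by $O(\tau^2L)$. Moving the center from $q_0$ to $e_3$ costs $O(\tau\cdot\tau L)$. The remaining pieces have area $O(\tau^2)$ and lie in a ball of radius $O(\tau L)$.

\emph{Proof of $(ii)$.} First regard $f$ as an independent variable, and work in the coordinates $\Phi_1$. The map $B$ acts only on the disc and on the support of $\chi$, whose areas are $O(\rho^2)$. The function $\hat H$ enters through its integral over the region between the bud, the disc and the sphere, whose volume, counted with multiplicity, is $\lesssim\tau$. With \eqref{hardy} and $|\dot g|\le Cr\|\nabla\dot g\|_2/\rho$ for $r\le\rho/2$, this gives
$$
\partial^2_{\xi,s}\mathcal G\lesssim\rho^2\mathsf d^2,\qquad\partial_{\xi,s}\partial_{g,f}\mathcal G\lesssim\rho\,\mathsf d\,(\|\nabla\dot g\|_2+\|\nabla\dot f\|_2).
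$$
In the first derivative the upper sheet and the disc nearly cancel: their positions differ by $\lesssim\tau$ and their tangent planes by $\lesssim\tau/r$. Hence $\partial_{\xi,s}\mathcal G\lesssim\tau\rho\,\mathsf d$. Restoring the factor $\ell^2$ does not affect these bounds.

The second derivative in $(g,f)$ is $Q(\chi\dot g+\dot f)-\int_D|\nabla\dot g|^2$, up to an error $\lesssim\eta(\|\nabla\dot g\|_2^2+\|\nabla\dot f\|_2^2)$. Now $\dot g$ is harmonic up to $O(\eps)$ and vanishes at the origin, and $|\nabla\dot g|\le C\|\nabla\dot g\|_2/\rho$ for $r\le\rho/2$. Comparing the upper sheet with the flat disc as in Subsection A.2, we get
$$
Q(\chi\dot g)-\int_D|\nabla\dot g|^2\lesssim\eta\|\nabla\dot g\|_2^2,\qquad Q(\chi\dot g,\dot f)\lesssim\eta\|\nabla\dot g\|_2\|\nabla\dot f\|_2 .
$$
Eliminating $f$ leaves the first derivatives unchanged. With $p=(\xi,s,g)$, it replaces $\partial_p^2\mathcal G$ by
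$$\partial_p^2\mathcal G-\partial_p\partial_f\mathcal G\,(\partial_f^2\mathcal G)^{-1}\partial_f\partial_p\mathcal G .$$
By Lemma \ref{L:linear} the inverse has norm $\lesssim1$ on $\mathcal H^*$, and $(ii)$ follows.

\emph{Proof of $(iii)$.} The derivative $\partial_g\mathcal G$ consists of three terms. The first is $\alpha\cdot Z_1(\chi\dot g)$. The second is the integral of $\dot g$ against a bounded density on $D$. As $\dot g$ is determined by its boundary values, both are represented on $\partial D$ by densities of norm $\lesssim\eta\tau/\rho$. The third is the difference of the conormal terms of the bud and of the disc. Its density is $t/\rho$, up to an error $\lesssim\eta\tau/\rho$. Since $\dot g(0)=0$, we may subtract any multiple of the harmonic measure at the center, whose density is constant up to a factor $1+O(\eps)$. This removes the term $t/\rho$.

\emph{Proof of $(iv)$.} Under this variation $B$, $(\hat H-1)/\tau$ and $\ell$ change at a rate $\lesssim\eps$. As in $(ii)$, they contribute $\lesssim\eps\tau\rho$. The quantities $s$, $g$ and $t$ change at a rate $\lesssim\eps\tau$. The first two contribute $\lesssim\eps\tau^2$. The variation of $t$ does not move the boundary, so by \eqref{mult} it contributes $\lesssim(|\alpha|+|\beta|)\eps\tau$. \qed

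\begin{thebibliography}{99}

\bibitem{BC} H. Brezis and J.-M. Coron, Convergence of solutions of $H$-systems or how to blow bubbles, \emph{Arch. Rational Mech. Anal.} 89 (1985), 21--56.

\bibitem{Bu} A. Butscher, A gluing construction for prescribed mean curvature, arXiv:0902.3499.

\bibitem{BM} A. Butscher and R. Mazzeo, Constant mean curvature hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, arXiv:0812.3133.

\bibitem{Ca} P. Caldiroli, $H$-bubbles with prescribed large mean curvature, \emph{Manuscripta Math.} 113 (2004).

\bibitem{CIM} P. Caldiroli, A. Iacopetti and M. Musso, On the non-existence of compact surfaces of genus one with prescribed, almost constant mean curvature, close to the singular limit, arXiv:2008.13531.

\bibitem{CM1} P. Caldiroli and R. Musina, Existence of minimal $H$-bubbles, \emph{Commun. Contemp. Math.} 4 (2002), 177--209.

\bibitem{CM2} P. Caldiroli and R. Musina, Existence of $H$-bubbles in a perturbative setting, \emph{Rev. Mat. Iberoamericana} 20 (2004), 611--626.

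\bibitem{CM3} P. Caldiroli and R. Musina, Bubbles with prescribed mean curvature: the variational approach, \emph{Nonlinear Anal.} 74 (2011), 2985--2999.

\bibitem{CMu} P. Caldiroli and M. Musso, Embedded tori with prescribed mean curvature, arXiv:1709.08495.

\bibitem{CPS} G. Cerami, D. Passaseo and S. Solimini, Infinitely many positive solutions to some scalar field equations with nonsymmetric coefficients, \emph{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{CZ} D. R. Cheng and X. Zhou, Existence of constant mean curvature 2-spheres in Riemannian 3-spheres, arXiv:2012.13379.

\bibitem{CS} A. C.-P. Chu and D. Stern, Minimal surface doublings and electrostatics for Schr\"odinger operators, arXiv:2509.18630.

\bibitem{Fe} V. Felli, A note on the existence of $H$-bubbles via perturbation methods, \emph{Rev. Mat. Iberoamericana} 21 (2005), 163--178.

\bibitem{GZ} R. Gao and M. Zhu, Min-max theory and existence of $H$-spheres with arbitrary codimensions, arXiv:2407.11945.

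\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Ho} H. Hopf, \emph{Differential Geometry in the Large}, Lecture Notes in Math. 1000, Springer, 1983.

\bibitem{Ka} N. Kapouleas, Complete constant mean curvature surfaces in Euclidean three-space, \emph{Ann. of Math.} 131 (1990), 239--330.

\bibitem{KM} N. Kapouleas and P. McGrath, Generalizing the linearized doubling approach, I, \emph{Camb. J. Math.} 11 (2023).

\bibitem{Ma} L. Mazurowski, Prescribed mean curvature min-max theory in some non-compact manifolds, arXiv:2204.07493.

\bibitem{RS} S. Rota Nodari and S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, \emph{Int. Math. Res. Not.} (2015).

\bibitem{TW} A. Treibergs and S. W. Wei, Embedded hyperspheres with prescribed mean curvature, \emph{J. Differential Geom.} 18 (1983), 513--521.

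\bibitem{WY} J. Wei and S. Yan, Infinitely many positive solutions for the nonlinear Schr\"odinger equations in $\R^N$, \emph{Calc. Var. Partial Differential Equations} 37 (2010).

\bibitem{Y} S.-T. Yau, Problem section, in \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\end{thebibliography}

\end{document}
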